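# An exact solution for all monochromatic arm exponents of planar percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponent $\xi_k$ of $k$ disjoint black arms in critical site percolation on the triangular lattice, for every $k\ge2$. It is given by one scalar integral equation in which $k$ appears only as a power. As a consequence, the monochromatic and polychromatic exponents are exponentially close: $\xi_k-(k^2-1)/12\sim(2\pi)^{-3/2}\sqrt k\,(\sqrt3/2)^k$.

## 1. Introduction

Colour the sites of the triangular lattice black or white with probability $1/2$. The probability that $k$ disjoint black paths join a fixed large circle to the circle of radius $n$ is $n^{-\xi_k+o(1)}$. If arms of both colours are prescribed, the exponent is $\alpha_k=(k^2-1)/12$ [SW]. The following was known about $\xi_k$.

- Lawler, Schramm and Werner [LSW] proved that $\xi_1=5/48$.
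- Beffara and Nolin [BN] proved that $\xi_k$ exists and that $\alpha_k<\xi_k<\alpha_{k+1}$.
- Nolin, Qian, Sun and Zhuang [NQSZ] found $\xi_2=0.3566668\ldots$ as a root of an elementary equation.
- Cai [C] characterized $\xi_3=0.76928375\ldots$ as the spectral threshold of a family of integral operators. For $k\ge4$, [C] states a spectral characterization by a recursively defined operator on a $(k-2)$-dimensional simplex, with a proof sketched in a supplementary note.

We derive a different eigenvalue problem for every $k$, and then solve it. Put

$$r(p)=\frac{\sqrt3}{2\cosh(\pi p/3)},\qquad K(p,q)=\frac1{4\pi}\int_0^\infty\frac{\cos(qx)\,(\cosh\frac x2-\cos px)}{\sinh\frac x2\,\sinh\frac{3x}2}\,dx .$$

**Theorem 1.** For every $k\ge2$, the equation

$$L(p)=-\log\Big(1-r(p)^k\exp\Big(-\int_{\mathbb R}K(p,q)L(q)\,dq\Big)\Big)\tag{1.1}$$

has a unique nonnegative solution $L_k\in L^1(\mathbb R)$, and

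$$\xi_k=\frac{(k+\delta_k)^2-1}{12},\qquad \delta_k=\frac1{2\pi}\int_{\mathbb R}L_k(p)\,dp .$$

**Corollary 2.** Let $m_k=\frac1{2\pi}\int r^k$. Then $\delta_k=m_k\big(1+O((\sqrt3/2)^k)\big)$, and hence

$$\xi_k-\alpha_k\sim\frac{\sqrt k}{(2\pi)^{3/2}}\Big(\frac{\sqrt3}2\Big)^k\qquad(k\to\infty).$$

Iterating (1.1) with a coarse quadrature gives the values below. They are not certified and are not used in the proofs. The first two agree with [NQSZ] and [C].

| $k$ | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|
| $\xi_k$ | 0.35667 | 0.76928 | 1.3460 | 2.0884 | 2.9974 |

*Proof of existence and uniqueness, and of the corollary.* Up to a positive constant, $K(p,\cdot)$ is the Fourier transform of

$$\frac{\sinh(x/4)}{\sinh(3x/2)}\cdot\frac1{\cosh(x/4)}+\frac{1-\cos px}{x^2}\cdot\frac{x}{\sinh(x/2)}\cdot\frac x{\sinh(3x/2)} .$$

Every factor is positive definite, and the sum is at most $(\frac14+p^2)x/\sinh(3x/2)$. Hence

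$$0\le K(p,q)\le\tfrac{\pi}{144}(1+4p^2).$$

Also $r^k/(1-r^k)\le3/(1+4\sinh^2(\pi p/3))$, and the integral of this bound against $1+4p^2$ is at most $\frac92+3\pi$. So the right side of (1.1) is a contraction, of ratio less than $1/3$, on the nonnegative functions in $L^1$. It reverses order, so its iterates from $0$ are alternately upper and lower bounds. In particular

$$r^k\big(1-C(1+p^2)\delta_k\big)\le L_k\le-\log(1-r^k).$$

Given the formula for $\xi_k$, the corollary follows by Laplace's method. ∎

**Method.** Gwynne and Miller [GM] showed that the two boundary lengths of an SLE$_6$ on a quantum disk are independent stable processes, reweighted by the disk partition function. We use the discrete form of this fact, which comes from Angel's peeling process [A].

Section 3 cuts a percolated annulus into disks, each carrying one such exploration. Section 4 sums over random triangulations and obtains a transfer operator. Sections 5 and 6 return to the lattice through the modulus of the Brownian annulus, following a strategy of [ARS, SXZ] that is also used in [C]. Section 7 identifies the operator as a transfer matrix of the integrable Faddeev–Volkov model and computes its eigenvalue.

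Throughout, $k\ge2$ is fixed, and $C$ denotes positive constants that may depend on it.

## 2. The transfer operator

For $t\in\mathbb R^k$, indices are taken modulo $k$, $\bar t$ is the mean of the coordinates, and $t+s$ adds $s$ to each coordinate. Let $\operatorname{osc}t=\max t_i-\min t_i$ and $V(t)=\sum|t_i-t_{i+1}|\ge2\operatorname{osc}t$. Put $c=3\sqrt3/(2\pi)$ and

$$w(t)=\frac{\sinh t}{\sinh(3t/2)},\qquad \mu(dt)=\prod_i\frac{c\,dt_i}{2\cosh\frac32(t_i-t_{i+1})},$$

$$Tf(t)=\int\prod_iw(t_i-t_i')\,w(t_i-t'_{i+1})\,f(t')\,\mu(dt').$$

Write $\mu=d\bar t\otimes\mu_0$, with $\mu_0$ on $H=\{\bar t=0\}$. The Fourier transform of $c/(2\cosh\frac32t)$ is $r$, so $\mu_0$ has mass $m_k$.

The function

$$F(t)=e^{t/2}w(t)=1-\frac1{1+e^t+e^{2t}}$$

is a distribution function, and $F(t)=e^tF(-t)$. Let $X_{ij}$ be independent variables with this law. For functions $h$ on $H$ define

$$S_\delta h(t)=\frac1\delta\int_H\mathbb E\big[e^{\delta J(t,t')}\big]h(t')\,\mu_0(dt'),\qquad J(t,t')=\max_{i,\ j\in\{i,i+1\}}(X_{ij}+t_i-t'_j).$$

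For $-2k<\operatorname{Re}\delta<0$ we have $\int e^{\delta s}\,\mathbb P(J\le s)\,ds=-\mathbb E[e^{\delta J}]/\delta$. Therefore, in this range,

$$T\big(e^{(k+\delta)\bar t}h\big)=-e^{(k+\delta)\bar t}S_\delta h.\tag{2.1}$$

Let $\mathcal X$ be the Banach space of continuous functions on $H$ that are $O(e^{0.7\operatorname{osc}t})$. The variable $J$ lies between the mean of the $X_{ij}$ and $\max X_{ij}+\operatorname{osc}t+\operatorname{osc}t'$. So for $-2k<\operatorname{Re}\delta<0.7$, the family $\delta S_\delta$ is holomorphic, is Hilbert–Schmidt on $L^2(\mu_0)$, and maps $L^2(\mu_0)$ into $\mathcal X$. At $\delta=0$ it is the rank-one map $h\mapsto\int h\,d\mu_0$.

For $\delta>0$ the kernel of $S_\delta$ is positive. Its spectral radius $\rho(\delta)$ is therefore a simple eigenvalue, and is the only eigenvalue with a nonnegative eigenfunction.

**Lemma 3.** There is $d_k\in(0,2/3)$ such that $\rho>1$ on $(0,d_k)$, $\rho(d_k)=1$, and $\rho<1$ on $(d_k,2/3]$.

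*Proof.* The kernel is log-convex in $\delta$, hence so is $\rho$. Also $\rho(0+)=\infty$. It remains to show that $\rho(2/3)<1$.

For independent $X,X'$ of law $F$ we have $\mathbb Ee^X=1/c$ and $\mathbb Ee^{\min(X,X')}=\frac{4\pi}{9\sqrt3}-\frac13>0.47$. Let $h=\sum e^{t_i}$. Bound the maximum over $i$ by a sum, and use $\max(x,y)=x+y-\min(x,y)$ for the two values of $j$. This gives

$$S_1h\le(\beta_k-0.47m_k)h,\qquad\beta_k=\frac2c\int\sum_je^{t_j-t_1}d\mu_0 .$$

Jensen's inequality, with the test function $h^{2/3}$, now gives $\rho(2/3)^3\le\frac{27}8m_k(\beta_k-0.47m_k)^2$. By Fourier inversion,

$$\beta_k=\frac1{\pi c}\sum_{j=0}^{k-1}\int r(p+\tfrac i2)^j\,r(p-\tfrac i2)^{k-j}dp=2-\frac1{\pi c}\int\frac{r^{k+2}}{1-r^2}\,dp .$$

For the second equality, sum the geometric series and shift the two resulting contours by $\mp i/2$. The pole at $p=0$ contributes the term $2$.

Thus $\beta_k<2$ and $\beta_{k+2}=\beta_k+2m_{k+2}/c$, with $\beta_2=\frac23+\frac{\sqrt3}\pi$ and $\beta_3=\frac{11}8$. Moreover $m_2=\frac9{4\pi^2}$, $m_3=\frac{9\sqrt3}{32\pi}$ and $m_{k+2}=\frac{3k}{4(k+1)}m_k$.

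For $k=2,3,4,5$, the quantity $m_k(\beta_k-0.47m_k)^2$ is below $0.29,\ 0.27,\ 0.24,\ 0.21$ respectively. For $k\ge6$ it is below $4m_6<0.28$. All these numbers are less than $8/27$. ∎

Sections 3–6 prove that $\xi_k=((k+d_k)^2-1)/12$. Section 7 proves that $d_k=\delta_k$.

## 3. Cutting an annulus into bricks

Let $M$ be a loopless triangulation of an annulus, with disjoint simple boundary cycles called top and bottom. Its vertices are coloured, and the boundary is black. A *crossing* is a simple black path from top to bottom that meets the boundary only at its ends. Let $N$ be the maximal number of disjoint crossings. By Menger's theorem and planarity, $N$ is also the least number of black vertices on a non-contractible cycle.

We work in the universal cover, a horizontal strip. A *system* is a left-to-right sequence $(\gamma_j)_{j\in\mathbb Z}$ of disjoint crossings in which $\gamma_{j+k}$ is the translate of $\gamma_j$. The *apex* of an edge of a crossing is the third vertex of the triangle on its left. The edge is *tied* to a black path if its apex lies on that path or is joined to it by a white path. A system is *tight* if every edge of $\gamma_{j+1}$ is tied to $\gamma_j$, for all $j$.

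A *zigzag* is a non-contractible simple black cycle with $2k$ distinct marked corners, alternately called high and low. A *wall* is a honeycomb-shaped decomposition of $M$, defined as follows.

- Some zigzags, possibly none, cut $M$ into *layers*.
- In each layer, $k$ disjoint black paths, the *verticals*, join the low corners above (or the top boundary) to the high corners below (or the bottom boundary). A vertical may be a single vertex. There are no other intersections.
- The verticals cut each layer into $k$ *bricks*. The *right side* of a brick consists of its right vertical and those of its zigzag sides that are adjacent to this vertical. We require every edge of the right side to be tied to the left vertical.

Thus a wall with one layer is a tight system, up to a shift of indices.

Let $D$ be either $M$ or the part of an annulus below a zigzag. Call $D$ *admissible* if verticals can be chosen that make it a single layer.

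**Proposition 4.** $M$ is admissible if and only if $N=k$. For every $D$,

$$\#\{\text{layers filling }D\}=\mathbf 1_{\{D\text{ admissible}\}}+\#\{(\zeta,\mathcal L)\},\tag{3.1}$$

where $\zeta$ ranges over zigzags whose lower part is admissible, and $\mathcal L$ over layers filling the part of $D$ above $\zeta$.

*Proof.* We show that the tight systems are the points of a box in a lattice $\mathbb Z^m$, and that the walls are its unit cubes of all dimensions.

*Step 1: comparison.* Let $\gamma$ be tight. A *backward path* is a path whose successive black vertices lie on $\gamma_j,\gamma_{j-1},\dots$, one on each. Following ties gives an infinite backward path from each vertex of the system, and from the apex of each of its edges.

The projection of this path to $M$ repeats a black vertex. Between two repetitions it winds some number $n$ of times and has $nk$ black vertices. This closed walk contains at least $n$ non-contractible cycles, each with at least $N\ge k$ black vertices. Hence $N=k$, and the path reaches a black vertex of a *minimal cycle*, that is, a non-contractible cycle with exactly $k$ black vertices. Call such vertices *essential*.

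Assume from now on that $N=k$. Each crossing of any system meets each minimal cycle exactly once. So each essential vertex $u$ of the cover has a *label* $\iota(u)$, the index of its crossing.

Let $C_0,\dots,C_m$ be the components of the union of the minimal cycles, from top to bottom. Labels increase by one along minimal cycles, so the labels of two systems differ by a constant on each $C_i$. Relative to a reference system, the successive differences of these constants form the *twist vector* of a system, an element of $\mathbb Z^m$.

A path can pass a crossing only at a black vertex. This gives the following comparison.

> **(∗)** Let $\gamma$ be tight and let $\gamma'$ be any system. If a vertex or edge of $\gamma_j$ has a backward path to an essential vertex $u$ with $\iota'(u)\le\iota(u)$, then it is weakly left of $\gamma'_j$.

In particular, there is at most one tight system with given labels.

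*Step 2: the box.* A leftmost system with given labels is tight. Indeed, regard $\gamma_j$ as white and follow the interface on its right. The black side of this interface contains a crossing, weakly left of $\gamma_{j+1}$, all of whose edges are tied to $\gamma_j$. It can replace $\gamma_{j+1}$ periodically. The labels do not change, since $k\ge2$ and the other crossings stay in place.

Fix a minimal cycle $c_i\subset C_i$ for each $i$. Two systems can be spliced along $c_i$. Splicing preserves tightness, because a white path that meets $c_i$ can follow it to the previous crossing. So the possible twist vectors form a product set, and the part of a tight system between $c_{i-1}$ and $c_i$ depends only on coordinate $i$. The parts above $c_0$ and below $c_m$ are fixed.

Given two systems, the right envelopes of $\gamma_j\cup\gamma'_j$ form a system with labels $\min(\iota,\iota')$. Applying this after shifting the indices of $\gamma$ shows that each factor of the product is an interval. So the tight systems are the points of a box $\prod_i\{0,\dots,n_i\}$.

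*Step 3: neighbouring points differ by a zigzag.* Let $\gamma,\gamma'$ be tight, with $\iota'=\iota$ on the *upper* components $C_0,\dots,C_{i-1}$ and $\iota'=\iota+1$ on the remaining *lower* components. By (∗), $\gamma'_j$ lies weakly between $\gamma_{j-1}$ and $\gamma_j$.

Let $v\in\gamma_j\cap\gamma'_j$. A $\gamma'$-backward path from $v$ cannot reach a lower essential vertex, since (∗) would put $v$ weakly left of $\gamma_{j-1}$. So it reaches an upper one. Counting its black vertices shows that it is also a $\gamma$-backward path. Continue it forever along a minimal cycle.

A backward path from an edge of $\gamma_j$ above $v$ either meets this ray, and can then follow it, or stays above it. In both cases it reaches an upper essential vertex. By (∗), that edge belongs to $\gamma'_j$.

Hence $\gamma_j\cap\gamma_j'$ is a common initial segment. Symmetrically, $\gamma_{j-1}\cap\gamma'_j$ is a common final segment. The remaining middle parts of all the $\gamma_j$ and $\gamma'_j$ form a zigzag between $c_{i-1}$ and $c_i$.

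*Step 4: walls are cubes.* A wall can be *resolved* into a system: at each zigzag, continue all verticals along the side to their left, or all along the side to their right. The condition on bricks is equivalent to tightness of all resolutions. It clearly implies tightness. Conversely, for each brick, some resolution has one crossing that contains its whole right side, while the previous crossing meets the brick only in its left vertical.

By Step 3, each unit cube of the box therefore gives a wall. In the other direction, each layer of a wall contains essential vertices, because backward paths from its verticals can be kept inside it. Changing the resolution at one zigzag shifts by one exactly the labels below it. So the resolutions form a unit cube, with different zigzags corresponding to different coordinates.

A zigzag also determines the unit step in its coordinate. Indeed, the index of the crossing through a corner is the minimum of $\iota(u)+n$ over paths with $n+1$ black vertices from an essential vertex $u$ to the corner. This minimum is attained at an upper vertex for a high corner, and at a lower vertex for a low corner. With the other coordinates held fixed, this determines the twist of each resolution.

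For $D=M$, identity (3.1) now reads

$$\prod_i(1+n_i)=1+\sum_in_i\prod_{j<i}(1+n_j).$$

If $D$ lies below a zigzag, glue any fixed layer on top and apply the same identity to the coordinates below that zigzag. ∎

## 4. Summing over triangulations

Give a coloured triangulation with $n$ triangles the weight $27^{-n/2}$. After summing over colours, this is the critical Boltzmann weight $2/27$ per inner vertex, up to a function of the perimeters. Tutte's partition function of loopless triangulations of an $n$-gon is (see [AS])

$$Z_n=\frac{(2n-4)!}{(n-2)!\,n!}\Big(\frac94\Big)^{n-1}\sim C\,9^nn^{-5/2}.$$

**The walk.** Consider the continuous-time walk that jumps by $+1$ at rate $1$ and by $-j$ at rate $3\cdot9^{-j}Z_{j+1}$. Its total rate is $3/2$, and

$$z^{-1}-1+\sum_{j\ge1}3\cdot9^{-j}Z_{j+1}(z^j-1)=\chi(z):=\frac{(1-z)^{3/2}}z .$$

Let $u_a(t)$ be the probability that the walk started at $a\ge0$ is at $0$ at time $t$ and has not been negative. Let $\hat u_a$ be its Laplace transform. The backward equation gives

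$$(q-\chi(z))\sum_az^a\hat u_a(q)=1-\hat u_0(q)/z.$$

Hence $\hat u_0(q)$ is the root $z(q)\in(0,1)$ of $\chi(z)=q$, and

$$W(q,q'):=\sum_{a\ge1}\hat u_{a-1}(q)\,z(q')^a=\frac{z(q')-z(q)}{q-q'}.\tag{4.1}$$

Explicitly, $z(q)=1-\frac34\cos^{-2}\big(\frac13\arccos\frac{3\sqrt3}{2q}\big)$. This function exchanges the upper and lower half-planes and vanishes at infinity. Near $0$ it satisfies $1-z(q)\sim q^{2/3}$. So

$$z(q)=\int_0^{3\sqrt3/2}\frac{\sigma(x)\,dx}{q+x},\qquad0\le\sigma(x)\le Cx^{2/3},\qquad\sigma(x)\sim\frac c3x^{2/3}\quad(x\to0).\tag{4.2}$$

By (4.1), $u_a(t)=\int\sigma(x)e^{-xt}P_a(x)\,dx$, where the polynomials $P_a$ are given by $\sum_az^aP_a(x)=1/(z(x+\chi(z)))$.

**One brick.** Suppose the left vertical has $\ell\ge0$ edges, the right side has $d\ge1$ edges, and the remaining upper and lower sides have $a,b\ge1$ edges. Recolour the left vertical white and peel along the resulting interface. The two boundary lengths follow the jump chain of two independent copies of the walk, started at $\ell$ and $a+b+d-2$.

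Without the tie condition, and with weight $1/27$ per coloured inner vertex, the total weight is $9^{\ell+a+b+d-2}$ times the expected number of visits to $(0,0)$ before leaving the quadrant. This number is three times the expected time spent there.

An edge of the right side is tied exactly when the interface visits its triangle. This means that the edge is removed by a jump $-1$ with a degenerate enclosed 2-gon, and such jumps have rate $1/3$. Converting to the weight per triangle, the total weight of these bricks is

$$3^{(\ell+a+b-d)/2}\int_0^\infty u_\ell(t)\,\big(u_{a-1}*u_{b-1}*u_0^{*(d-1)}\big)(t)\,dt .$$

Every inner edge of a wall is on the right side of exactly one of its two bricks, so the powers of $3$ cancel there. We absorb those on the boundary of a region into its weight. The brick weight then becomes

$$\int\sigma(x)\,P_\ell(x)\,\hat u_{a-1}(x)\,\hat u_{b-1}(x)\,z(x)^{d-1}dx.$$

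**Layers.** Give brick $i$ the variable $x_i$ and sum over the lengths of the verticals. Since $\sum_\ell P_\ell(x)z(x')^\ell=1/(z(x')(x+x'))$, this produces the measure

$$\mathsf D(dx)=\prod_i\frac{\sigma(x_i)\,dx_i}{z(x_i)^2\,(x_i+x_{i+1})}.$$

To justify the summation, insert a factor $y^\ell$. The calculation converges absolutely for small $y$. It extends to $y<1$ by Pringsheim's theorem, since the brick weights are nonnegative, and to $y=1$ by monotone convergence.

By (4.1), summing over the length of a zigzag side gives a factor $W$ between the two adjacent bricks. So adding a layer applies the operator

$$\mathsf Tf(x)=\int\prod_iW(x_i,x_i')\,W(x_i,x'_{i+1})\,f(x')\,\mathsf D(dx').$$

Likewise, a boundary of $M$ with weight $z(q)$ per edge contributes $\mathsf b_q(x)=\prod_iW(x_i,q)$.

Let $\mathsf f(x)$ be the total weight of admissible regions below a zigzag with numbered corners. We include a factor $z(q')$ per bottom edge. We also include the factors $\hat u_{\,\cdot}(x_i)\,z(x_i)^{\,\cdot}$ that the bricks above would assign to the sides of the zigzag. Then $\mathsf f$ is nonnegative and decreases in each $x_i$. Summing (3.1) gives

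$$\mathsf f+\mathsf T\mathsf f=\mathsf T\mathsf b_{q'}.\tag{4.3}$$

Let $A(a,b)$ be the total weight of annuli with perimeters $a,b$, rooted on the top boundary. Let $A_k(a,b)$ be the weight of those with $N=k$. Summing (3.1) for $D=M$ gives

$$k\,|z'(q)|\sum_{a,b}A_k(a,b)\,z(q)^{a-1}z(q')^b=\int(-\partial_q\mathsf b_q)\,\mathsf b_{q'}\,d\mathsf D'-\int(-\partial_q\mathsf b_q)\,\mathsf f\,d\mathsf D.\tag{4.4}$$

The factor $k$ counts the numberings of the top bricks. The measure $\mathsf D'$ is $\mathsf D$ with $1$ subtracted from each factor $1/(z(x')(x+x'))$, because the verticals of a one-layer wall have $\ell\ge1$.

**The scaling limit.** Put $x_i=n^{-3/2}e^{3t_i}$, $q=n^{-3/2}e^{3s}$ and $q'=n^{-3/2}$, and multiply functions of $x$ by $\prod x_i^{1/3}$. We have $W(q,q')=\int\sigma(y)\,dy/((y+q)(y+q'))$. By (4.2), all kernels and measures therefore converge pointwise as $n\to\infty$, and are bounded by constant multiples of their limits. In these limits,

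- $W(x,x')$ becomes $(x^{2/3}-x'^{2/3})/(x-x')=(xx')^{-1/6}w(t-t')$;
- $\mathsf D$ and $\mathsf D'$ both become $\prod x_i^{2/3}\,\mu(dt)$.

So $\mathsf T$ becomes $T$, and $\mathsf b_{q'}$ becomes $B(t):=\prod F(t_i)$.

The rescaled $\mathsf f$ is bounded, by (4.3). Take a weak-∗ convergent subsequence. By (4.3) again, it converges pointwise. Its limit $f$ satisfies

$$f\ge0,\qquad f+Tf=TB,\qquad e^{-k\bar t}f(t)\text{ decreases in each }t_i .\tag{4.5}$$

Put $g=B-f$ and $B'=\sum_i\partial_iB$. Along the subsequence, (4.4) gives

$$\Phi(s):=\int B'(t-s)\,g(t)\,\mu(dt)=\lim\frac{2ke^{2s}}n\sum_{a,b}A_k(a,b)\,z(q)^az(q')^b.\tag{4.6}$$

**The total weight.** We also need

$$A(a,b)\sim\frac{C\sqrt a}{\sqrt b\,(a+b)}\qquad(a,b\to\infty),\tag{4.7}$$

together with an upper bound of the same form for all $a,b$.

To see this, peel from the top until a triangle touches the bottom. If the current perimeter is $\ell$, the remaining disk has weight $Z_{\ell+b+1}-O(Z_{\ell+2}Z_{b+1})$, where the subtracted term excludes loops. The perimeter follows the jump chain of the walk above, killed below $2$. Its upward jumps are $+1$, so its Green function is $C\sum_{2\le j\le\min(a,\ell)}\hat u_{a-j}(0)$.

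Now $\sum z^a\hat u_a(0)=(1-z)^{-1/2}$. Hence $A(a,b)$ is asymptotic to, and bounded by, constant multiples of $\sum_{j\le a}(a-j+1)^{-1/2}(j+b)^{-3/2}$. This gives (4.7).

## 5. Returning to the triangular lattice

Let $\mathcal P_k(\tau)$ be the upper limit, as the mesh tends to zero, of the lattice probability of $k$ disjoint black crossings of $\{e^{-2\pi\tau}<|z|<1\}$. By [BN] and quasi-multiplicativity [N], $\mathcal P_k(\tau)=e^{-2\pi\xi_k\tau+o(\tau)}$. We use five known results.

1. **Lattice limit** [CN; SXZ, §2; SW]. The oriented interfaces converge to CLE$_6$. The limit is local, and is conformally invariant also in doubly connected domains. Almost surely it has finitely many loops above any given diameter, no arc retraces other arcs, and no boundary point of the disk is visited twice. Six alternating arms have exponent $35/12$, and $k$ disjoint arms in a half-plane have exponent $k(k+1)/6$.

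2. **Random triangulations** [HS]. Under the Cardy embedding, the rescaled metric, area measure and boundary measure of a loopless Boltzmann triangulation of the $n$-gon converge to those of the conformally embedded Brownian disk. The conditional law of the percolation loops given the map converges in probability to CLE$_6$.

3. **Discrete hulls** [AS, CL]. A hull is a metric ball with its holes filled. In the loopless uniform infinite planar triangulation (UIPT), a possible explored region with $v$ vertices and perimeter $b$ has probability proportional to $(2/27)^vC_b$, where $C_b\sim C9^b\sqrt b$. The rescaled hull perimeters converge to a time change of a stable process conditioned to stay positive. At radius $u$, the limit has a Gamma$(3/2)$ law with scale proportional to $u^2$.

4. **Brownian hulls** [LM]. Take the pointed Brownian disk of perimeter $1$. On the event that the hull of radius $u$ avoids the boundary, its perimeter has density $Cu^{-3}\sqrt b\,e^{-3b/(2u^2)}/(1+b)$. Given this perimeter, the complement is a Brownian annulus with perimeters $1,b$.

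5. **The modulus** [ARS]. Sample $b$ with density $1/(\pi\sqrt b(1+b))$, and let $\tau$ be the modulus of a Brownian annulus with perimeters $1,b$. Then $\tau$ has density $C\eta(2i\tau)$, where $\eta$ is Dedekind's function, and
$$\mathbb E[b^{iy}\mid\tau]=\frac{2\pi y/3}{\sinh(2\pi y/3)}\,e^{-2\pi\tau y^2/3}.$$

The embedding in item 2 is defined on vertices, but it is uniformly close to a homeomorphism onto the closed disk $\overline{\mathbb D}$. To see this, draw a fine 3-connected cubic graph containing $\partial\mathbb D$. By convergence of the metrics, its edges are approximated by paths of the map. After erasures near the vertices, these paths form a subdivision of the same graph. The planar embedding of that graph is unique, so the faces correspond and can be mapped to each other.

These faces have perimeter $O(n)$, while areas are of order $n^2$. Euler's formula therefore shows that the counting measures on edges and on vertices have proportional limits.

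**Lemma 5.** Let $G_n$ be triangulations of $\overline{\mathbb D}$, with mesh tending to zero, whose percolation loops converge in law to CLE$_6$. Let $U$ be $\mathbb D$ minus a closed Jordan domain contained in it. If the modulus $\tau$ of $U$ is a continuity point of $\mathcal P_k$, then $\mathbb P(N(U)\ge k)\to\mathcal P_k(\tau)$.

*Proof.* Consider two such sequences, coupled so that their interfaces have the same limit. Let $U\subset U'$ be annuli, with $U$ non-contractible in $U'$. Assume their boundaries are disjoint, except possibly for a common outer boundary $\partial\mathbb D$. Write $N$ and $N'$ for the crossing numbers in the two models. We claim that, for each $j$,

$$\mathbb P\big(N(U)=j,\ N'(U')>j\big)\to0.\tag{5.1}$$

*Six arms do not occur.* Suppose six disjoint arms, not all of one colour, run from radius $\varepsilon$ to a fixed radius. Then some interface crosses this annulus, and four of the arms avoid the sites adjacent to it. Explore that interface and switch colours as in [SW], which is possible on any triangulation. This bounds the probability by $\mathbb E[I;I\ge6]$, where $I$ is the number of crossing interfaces.

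Reimer's inequality gives $\mathbb P(I\ge6+2i)\le\mathbb P(I\ge6)\,\mathbb P(I\ge2)^i$. So the upper limit of the bound is at most $\varepsilon^{35/12+o(1)}$, which beats a union bound over $O(\varepsilon^{-2})$ centres. Passing to a subsequence and a Skorokhod coupling, we may assume that no interior ball of vanishing radius has six such macroscopic arms.

*White connections agree.* Shrink $U'$ slightly, so that its boundary curves inside $\mathbb D$ are level lines at which no limit loop has a local extremum. This excludes only countably many levels. The macroscopic interfaces of the two models in $U'$ are then in bijection and have the same limits.

In the universal cover, each interface has a white side and a black side. The side of one interface on which another lies is determined by the limit, since the second has a point off the first. Two interfaces bound the same white cluster exactly when each is on the white side of the other and no third one separates them. Such a third interface would be macroscopic. So this relation is eventually the same in both models.

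*Proof of (5.1).* If $j=0$, the lift of a white circuit lies in a cluster bounded by some macroscopic interface and by its translates. Hence the second model also has a white circuit.

Let $j\ge1$, and take a non-contractible cycle in $U$ with $j$ black vertices in the first model. Each of these vertices lies on a crossing. So both ends of every macroscopic white segment of the cycle touch macroscopic interfaces. The second model therefore contains macroscopic connected white sets which, together with at most $j$ vanishing balls, form a non-contractible chain.

If the second model had $j+1$ disjoint crossings, then at one of these balls two crossings would separate the incoming white set from the outgoing one. At an interior point this gives six arms. At a point of $\partial\mathbb D$ it gives two visits by the limit loops. Both are excluded, which proves (5.1).

When $\overline U\subset U'$, the argument uses only a neighbourhood of $U'$. So it also applies, in both directions and along arbitrary subsequences, to the lattice and a conformal image of the lattice in a round annulus. By monotonicity in the annulus, this proves the lemma for the lattice. Applying (5.1) in both directions to the lattice and $G_n$ proves it in general. ∎

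**Proposition 6.** For $0<\operatorname{Re}\nu<2$,

$$\hat\Phi(\nu):=\int e^{-\nu s}\Phi(s)\,ds=\frac{C\nu}{\sin\frac{\pi\nu}2\,\sin\frac{\pi\nu}3}\int_0^\infty(\mathcal P_k-\mathcal P_{k+1})(\tau)\,\eta(2i\tau)\,e^{\pi\nu^2\tau/6}d\tau.\tag{5.2}$$

*Proof.* Let $\varpi$ be any weak-∗ limit of $b\mapsto A_k(n,\lfloor bn\rfloor)/A(n,\lfloor bn\rfloor)$. We first show that

$$\varpi(b)=\mathbb E\big[(\mathcal P_k-\mathcal P_{k+1})(\tau)\mid b\big]\quad\text{for a.e. }b.\tag{5.3}$$

Mark an oriented edge of the Boltzmann disk, biasing by the number of edges. This number, divided by $n^2$, is uniformly integrable by Tutte's enumeration. So item 2 gives convergence to the pointed Brownian disk.

Peel by layers from the mark. As long as the explored region avoids the boundary, its complement is a Boltzmann annulus. By (4.7) and item 3, a region of perimeter $bn$ has density $c_n(1+o(1))/(1+b)$ relative to the UIPT, with a uniform bound of the same form. Here $c_n$ is a normalizing constant.

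The perimeter of the hull of rescaled radius $u$ thus has a limit density of the form in item 4, up to two constants. These constants also agree. Indeed, for almost every $u$, both total masses equal the probability that the Brownian hull avoids the boundary.

To test against a weak-∗ limit we need convergence in total variation. After radius $u$, continue peeling until the perimeter has increased by an independent uniform integer in $[0,\varepsilon n]$. Upward steps are $+1$. So by item 3, for fixed $u'>u$, this happens before radius $u'$ with probability tending to one as $n\to\infty$ and then $\varepsilon\to0$. In the same limits, the rescaled density of the stopped perimeter converges in $L^1$ to the density in item 4.

For $u''<u$, the stopped region eventually contains the Brownian hull of radius $u''$, and lies inside any Brownian hull of radius greater than $u'$. The modulus of the complement of a hull is monotone in the radius, and has a density by item 5. Apply Lemma 5 conditionally on the maps, and let $u',u''\to u$.

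It follows that, for almost every $u$, the two sides of (5.3) have the same integral against $\sqrt b\,e^{-3b/(2u^2)}/(1+b)$. Uniqueness of Laplace transforms gives (5.3).

By (4.6), (4.7) and dominated convergence,

$$\Phi(s)=C\iint e^{2s}\exp(-e^{2s}a-b)\,\varpi(b/a)\,\frac{\sqrt a\,da\,db}{\sqrt b\,(a+b)}.$$

Hence

$$\hat\Phi(\nu)=C\,\Gamma(\tfrac\nu2)\,\Gamma(1-\tfrac\nu2)\int b^{-\nu/2}\varpi(b)\,\frac{db}{\sqrt b\,(1+b)}.$$

Now apply (5.3) and item 5. ∎

## 6. The exponent is a root of $\rho=1$

Put $\nu_k=\sqrt{1+12\xi_k}$. By [BN], $\nu_k>k$. An annulus slit along a radius is conformally a half-annulus with half the logarithmic ratio of radii. Confining the arms to it gives $\xi_k\le k(k+1)/12$, by item 1. Thus

$$k<\nu_k\le\sqrt{k^2+k+1}<k+\tfrac23.\tag{6.1}$$

Since $\eta(2i\tau)\sim e^{-\pi\tau/6}$ and $\xi_{k+1}>\xi_k$, the integral in (5.2) converges for $0<\operatorname{Re}\nu<\nu_k$ and diverges for real $\nu>\nu_k$. Its integrand is nonnegative for real $\nu$. By Landau's theorem, **$\hat\Phi$ is singular at $\nu_k$**. We now locate the possible singularities from (4.5).

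Write $\nu=k+\delta$ and $\hat f_\nu(t)=\int e^{-\nu s}f(t+s)\,ds$. Define $\hat B_\nu$ and $\hat g_\nu$ in the same way.

**Lemma 7.** The $\mathcal X$-valued function $\hat g_\nu$ is meromorphic on $0<\operatorname{Re}\nu<k+0.7$. Its only possible pole in $(k,k+\frac23]$ is $k+d_k$.

*Proof.* For $0\le\beta<k$ we have $B\le e^{\beta\bar t}$. Hence $f\le TB\le Ce^{\beta\bar t}$ by (2.1). So the transforms converge for $0<\operatorname{Re}\nu<k$.

On $H$, the identity $F(t)=e^tF(-t)$ gives

$$b_\delta:=-\delta\hat B_\nu=\mathbb E\exp\big(\delta\max_i(X_{ii}+t_i)\big),$$

which is holomorphic in the whole strip. Put $y_\delta=-\delta\hat f_\nu$. By (4.5) and (2.1),

$$y_\delta=S_\delta(y_\delta-b_\delta).\tag{6.2}$$

The meromorphic Fredholm theorem and Lemma 3 continue $y_\delta$ to the strip, with no pole for $\delta\in(d_k,2/3]$.

Integration by parts shows that $y_\delta(t)$ is the Laplace transform of the measure $-d_s\big(e^{-ks}f(t+s)\big)$. This measure is positive by (4.5). Let $\delta_*\ge0$ be the abscissa of convergence of $\int y_\delta\,d\mu_0$. There is no pole to its left.

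If $\delta_*<d_k$, then Landau's theorem makes $\delta_*$ a pole, whose leading coefficient $v\neq0$ has one sign. The case $\delta_*=0$ is impossible: since $\int v\,d\mu_0\ne0$, the right side of (6.2) would have a pole of higher order than the left side. So $\delta_*>0$ and $v=S_{\delta_*}v$. This forces $\rho(\delta_*)=1$, contradicting Lemma 3. ∎

**Lemma 8.** $\hat\Phi$ is meromorphic on $0<\operatorname{Re}\nu<k+0.7$. Each of its poles is an integer or a pole of $\hat g_\nu$.

*Proof.* We use a sector decomposition, as for Feynman integrals. Write

$$g=\sum_{j<k}(-T)^jB+(-T)^kg.$$

Each resulting term of $\hat\Phi$ is an integral, modulo translations, over variables attached to the vertices of a graph. The graph has a vertex $o$ carrying $s$, followed by rows of $k$ vertices. The terms with $B$ have one more vertex, for the integration variable in $\hat B_\nu$. The last term has $k+1$ rows and a factor $\hat g_\nu$ on its last row. All these integrals converge absolutely for $0<\operatorname{Re}\nu<2$.

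Each edge contributes one of $w$, $1/\cosh(3\,\cdot/2)$, $F$ or $F'$, evaluated at the difference of its two variables. On each half-line, such a function is $e^{-\omega|t|}$ times an analytic function of $e^{-|t|}\in[0,1]$. The rate $\omega$ is $1/2$ between rows, $3/2$ within a row, and a nonnegative integer otherwise.

For a vertex set $\Sigma$, let $\omega(\Sigma)$ be the sum of the rates of the edges leaving $\Sigma$, when the variables in $\Sigma$ are lowered. It is an integer, because each vertex meets an even number of edges with half-integer rates.

The hyperplanes on which an edge difference vanishes cut the space into cones. Their extreme rays are vectors $-\mathbf 1_\Sigma$ with both $\Sigma$ and its complement connected. Subdivide into simplicial cones with the same rays, and write $t=\sum_\Sigma(\log y_\Sigma)\mathbf 1_\Sigma$. The product of the edge factors becomes $\prod y_\Sigma^{\omega(\Sigma)}$ times a function analytic on the closed unit cube.

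In the terms with $B$, the parameter $\nu$ only adds $0$ or $\pm\nu$ to each exponent. Integration by parts continues these terms, with poles only at integers.

In the last term, the same holds for each variable $y_\Sigma$ such that $\Sigma$ does not split the last row, because $\hat g_\nu$ is homogeneous. It remains to check absolute convergence in the other variables.

Take $\nu$ real, and suppose that $\Sigma$ contains $j$ vertices of the last row, where $0<j<k$. Since $|\hat g_\nu|\le Ce^{\nu\bar t+\operatorname{osc}t}$, the exponent of $y_\Sigma$ is at least

$$\omega(\Sigma)+\nu j/k-1-\nu\mathbf 1_{o\in\Sigma}.$$

Each split row contributes at least $3$ to $\omega(\Sigma)$, so this exponent is positive if $o\notin\Sigma$. If $o\in\Sigma$, then the connected set $\Sigma$ meets every row, and there are two cases.

- If $\Sigma$ splits every row, then $\omega(\Sigma)\ge3(k+1)$, which suffices.
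- Otherwise $\Sigma$ contains a whole row. This row is joined by $2(k-j)$ edge-disjoint paths to the last-row vertices outside $\Sigma$. So $\omega(\Sigma)\ge3+k-j$, and the exponent is at least $2-(k-j)(\nu/k-1)>1$. ∎

By (6.1) and these two lemmas, $\nu_k=k+d_k$. That is,

$$\xi_k=\frac{(k+d_k)^2-1}{12}.\tag{6.3}$$

## 7. Solving the eigenvalue problem

We use Baxter's commuting transfer matrices [B] and the triangularization method of [PG]. Related Wronskian identities and integral equations appear for the sinh-Gordon model in [BT, Z].

### 7.1 A commuting family

Let $G$ be the reciprocal of Ruijsenaars' hyperbolic gamma function with periods $2\pi/3$ and $\pi$ [R]. It is meromorphic and has no zeros or poles in $|\operatorname{Im}z|<5\pi/6$. It satisfies $G(z)G(-z)=1$, $\overline{G(z)}=G(-\bar z)$, and

$$\frac{G(z-i\pi/3)}{G(z+i\pi/3)}=2\cosh z,\qquad\frac{G(z-i\pi/2)}{G(z+i\pi/2)}=2\cosh\frac{3z}2 .$$

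As $\operatorname{Re}z\to\pm\infty$ in a horizontal strip,

$$G(z)=e^{\pm i(3z^2/(4\pi)+c_0)}\big(1+O(e^{-|\operatorname{Re}z|})\big),$$

with $c_0$ real.

Put $w_\theta(t)=G(t+i\pi\theta/6)/G(t-i\pi\theta/6)$. This function is even, and it is positive for real $|\theta|<5$. The difference equations give

$$w_1=w,\qquad w_3(t)=\frac1{2\cosh(3t/2)}.$$

The Faddeev–Volkov star–triangle relation (see [V, BMS]) states that, for positive $\theta_1,\theta_2,\theta_3$ with sum $5$,

$$\int\prod_{j=1}^3w_{5-\theta_j}(s-x_j)\,ds=C_\theta\,w_{\theta_1}(x_2-x_3)\,w_{\theta_2}(x_3-x_1)\,w_{\theta_3}(x_1-x_2).\tag{7.1}$$

The triangles in the kernel of $T$ have indices $1,1,3$, whose sum is $5$. This is what makes the problem solvable.

Define

$$\mathcal Z_\lambda(t,t')=\prod_jw_{1+\lambda}(t_j-t'_j)\,w_{1-\lambda}(t_j-t'_{j+1}),\qquad Q(\lambda)f(t)=\int\mathcal Z_\lambda(t,t')f(t')\,\mu(dt'),$$

so that $Q(0)=T$.

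Let $R=\pi|\operatorname{Im}\lambda|/6$. For $\theta=1\pm\lambda$, the asymptotics of $G$ give

$$|w_\theta(t)|\le Ce^{-\frac12\operatorname{Re}\theta\,\max(|t|,R)},\qquad e^{\theta t/2}w_\theta(t)=1+O(e^{-(t-R)})\quad(t\ge R).\tag{7.2}$$

These bounds are uniform on closed substrips of $|\operatorname{Re}\lambda|<4$. The function $\max(|t|,R)$ is convex and 1-Lipschitz, so

$$|\mathcal Z_\lambda(t,t')|\le C\exp\Big(-k\max(|\bar t-\bar t'|,R)+\tfrac12(|\operatorname{Re}\lambda|-1)^+V(t')\Big).\tag{7.3}$$

Thus, for $|\operatorname{Re}\lambda|<4$, $Q(\lambda)$ is a holomorphic family of operators on bounded continuous functions, and $\|Q(\lambda)\|\le C(1+R)e^{-kR}$.

**Lemma 9.** The operators $Q(\lambda)$ commute.

*Proof.* By analyticity we may take $-1<\lambda'<\lambda<1$. In the kernel of $Q(\lambda)Q(\lambda')$, use (7.1) to replace each triangle $(t_j,t'_j,t'_{j+1})$ by a star with centre $s_j$. The leg to $t_j$ has index $2$, whatever the value of $\lambda$. The integrals over the $t_j'$ now separate into factors

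$$U_j^{\lambda,\lambda'}=\int w_{4-\lambda}(x-s_{j-1})\,w_{4+\lambda}(x-s_j)\,w_{1+\lambda'}(x-t_j'')\,w_{1-\lambda'}(x-t''_{j+1})\,dx .$$

Multiply by $w_{\lambda-\lambda'}(s_{j-1}-t''_j)$, turn the triangle $(x,s_{j-1},t_j'')$ into a star, and integrate out $x$ by (7.1). The result is a constant times $U_j^{\lambda',\lambda}\,w_{\lambda-\lambda'}(s_j-t''_{j+1})$.

The added factors cancel in the cyclic product. So $Q(\lambda)Q(\lambda')=C\,Q(\lambda')Q(\lambda)$. The two products have the same positive spectral radius, so $C=1$. ∎

### 7.2 The Wronskian identity

**Lemma 10.** For $|\operatorname{Re}\lambda|<3/2$,

$$Q(\lambda-\tfrac52)Q(\lambda+\tfrac52)-Q(\lambda-\tfrac12)Q(\lambda+\tfrac12)=\Big(\frac{\sqrt3}{2\cos(\pi\lambda/3)}\Big)^kQ(-1).\tag{7.4}$$

*Proof.* Put $\alpha=\pi(1+\lambda)/6$ and $\beta=\pi(1-\lambda)/6$. For signs $\epsilon,\epsilon'$, let

$$E_{\epsilon\epsilon'}(\Delta)=\epsilon'\sinh(i\epsilon'\alpha-i\epsilon\beta-\Delta).$$

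Thus $E_{\pm\pm}=\sinh(i\pi\lambda/3\mp\Delta)$ and $E_{\pm\mp}=\sinh(i\pi/3\pm\Delta)$. Define the difference operator

$$\mathfrak t_\lambda f(t)=\sum_{\epsilon\in\{\pm1\}^k}\ \prod_jE_{\epsilon_j\epsilon_{j+1}}(t_j-t_{j+1})\ f(t+i\pi\epsilon/3).$$

A cyclic sign sequence has an even number of sign changes, so $\mathfrak t_{\lambda+3}=(-1)^k\mathfrak t_\lambda$.

*The transpose of $\mathfrak t_\lambda$ with respect to $\mu$ is $(-1)^k\mathfrak t_{-\lambda}$.* In the term indexed by $\epsilon$, shift the contour by $-i\pi\epsilon/3$. At a sign change, the pole of $w_3$ that is crossed is cancelled by the zero of $E_{\pm\mp}$, and $w_3E_{\pm\mp}$ turns into $w_3E_{\mp\pm}$. The diagonal entries satisfy $E^{\lambda}_{\pm\pm}=-E^{-\lambda}_{\mp\mp}$. This gives the claim for decaying functions analytic in $|\operatorname{Im}t_j|\le\pi/3$.

*Acting on the first argument of $\mathcal Z_\lambda$,*

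$$\mathfrak t_\lambda\mathcal Z_\lambda=(i\sin2\alpha)^k\mathcal Z_{\lambda+2}+(-i\sin2\beta)^k\mathcal Z_{\lambda-2}.\tag{7.5}$$

To prove this, write $[x]=2\cosh x$. The first difference equation for $G$ gives

$$w_\theta(x\pm\tfrac{i\pi}3)=w_{\theta+2}(x)\,[x\mp\tfrac{i\pi\theta}6],\qquad w_{\theta-2}(x)=w_{\theta+2}(x)\,[x+\tfrac{i\pi\theta}6]\,[x-\tfrac{i\pi\theta}6].$$

Divide (7.5) by $\prod_jw_{3+\lambda}(t_j-t'_j)\,w_{3-\lambda}(t_j-t'_{j+1})$. The left side becomes the trace of the product over $j$ of the $2\times2$ matrices

$$\big([y-i\epsilon\beta]\,E_{\epsilon\epsilon'}(y-x)\,[x-i\epsilon'\alpha]\big)_{\epsilon,\epsilon'},\qquad y=t_j-t'_{j+1},\quad x=t_{j+1}-t'_{j+1}.$$

Both row sums equal $i\sin2\alpha\,[y+i\beta][y-i\beta]$. So these matrices share the eigenvector $(1,1)$ and are simultaneously triangular. Since $\det E=\sin2\alpha\sin2\beta$, the other diagonal entry is $-i\sin2\beta\,[x+i\alpha][x-i\alpha]$. This proves (7.5).

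*Periodicity.* Take $\lambda$ imaginary, and compute the kernel of

$$Q(\lambda-\tfrac32)\,\mathfrak t_{\lambda+3/2}\,Q(\lambda+\tfrac32)$$

in two ways. First, apply (7.5) on the right. Second, transpose $\mathfrak t_{\lambda+3/2}$ to $\mathfrak t_{3/2-\lambda}$ and apply (7.5) on the left. For this, note that $\mathcal Z_{\lambda'}(t'',t)$ equals $\mathcal Z_{-\lambda'}(t,t'')$ up to a cyclic shift of $t''$. The contour shift is allowed, because the kernels are analytic in $|\operatorname{Im}t_j|<5\pi/12$ and decay exponentially.

Let $\Omega(\lambda)$ be $\cos^k(\pi\lambda/3)$ times the left side of (7.4). Equality of the two computations says exactly that

$$\Omega(\lambda+1)=\Omega(\lambda-1).$$

So $\Omega$ extends to an entire periodic function. By the norm bound on $Q$, it grows at most polynomially. Hence it is constant.

*The constant.* Since $G(i\pi/6)^2=w(0)=2/3$, the first difference equation gives, for small $t$ and $\varepsilon$,

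$$w_{5-\varepsilon}(t)\sim\frac1{6\,(t^2+(\pi\varepsilon/6)^2)}.$$

Thus $\varepsilon w_{5-\varepsilon}$ is an approximate identity. As $w_{-3}w_3=1$, we get $\varepsilon^kQ(4-\varepsilon)f\to c^kf$ boundedly and pointwise. Letting $\lambda\uparrow3/2$ gives

$$\Omega=(\pi c/3)^kQ(-1)=(\sqrt3/2)^kQ(-1).\qquad∎$$

### 7.3 The scalar equation

For $|\operatorname{Re}\lambda|\le5/2$, let $S_\delta(\lambda)$ be the operator on $\mathcal X$ whose kernel with respect to $\mu_0$ is

$$\frac{e^{\delta R}}\delta+\int e^{\delta s}\big(\mathbf 1_{s>R}-e^{ks}\mathcal Z_\lambda(t,t'+s)\big)\,ds.\tag{7.6}$$

This expression does not depend on the choice of the cutoff $R$. By (7.2) and (7.3), for $-2k<\operatorname{Re}\delta<0.7$ and $\delta\ne0$, it is bounded by

$$Ce^{0.7(\operatorname{osc}t+\operatorname{osc}t')+3V(t')/4}.$$

So $S_\delta(\lambda)$ is bounded on $\mathcal X$. For $\operatorname{Re}\delta<0$ it is the action of $-Q(\lambda)$ on homogeneous functions, as in (2.1). In particular $S_\delta(0)=S_\delta$. Lemmas 9 and 10 hold for $-S_\delta(\lambda)$ when $\operatorname{Re}\delta=-k$, and hence throughout this range of $\delta$ by analytic continuation.

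Let $0<\delta\le d_k$. The positive eigenfunction of $S_\delta$ is simple, so it is an eigenfunction of every $S_\delta(\lambda)$. Call the eigenvalue $\Lambda(\lambda)$. It is analytic, is real on the real axis, and satisfies $\Lambda(0)=\rho(\delta)\ge1$. It is also even, because reversing the cyclic order of the indices preserves the eigenfunction and changes $\lambda$ to $-\lambda$. At $\lambda=ip$, identity (7.4) becomes

$$|\Lambda(\tfrac52+ip)|^2=|\Lambda(\tfrac12+ip)|^2-r(p)^k\Lambda(1).\tag{7.7}$$

To take logarithms we must exclude zeros of $\Lambda$. We do this by continuity in $\delta$.

Put $v_\delta(\lambda)=\delta e^{-\delta R}\Lambda(\lambda)$. After the substitution $s\mapsto s+R$ in (7.6), the bounds (7.2) and (7.3) are uniform in $R$. The normalized eigenfunction is continuous in $\delta\in[0,d_k]$. So $v_\delta$ is bounded on the strip $|\operatorname{Re}\lambda|\le5/2$ and is continuous in $\delta$ for the supremum norm. At $\delta=0$ it is the constant $m_k$.

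Let $\mathcal I$ be the set of $\delta\in[0,d_k]$ with $\inf|v_\delta|>0$. It is relatively open and contains $0$. For positive $\delta\in\mathcal I$, define

$$L(p)=-\log\Big(1-\frac{r(p)^k\Lambda(1)}{|\Lambda(\frac12+ip)|^2}\Big).$$

By (7.7), $L$ is positive, even and exponentially decaying. Moreover

$$\log|\Lambda(\tfrac52+ip)|-\log|\Lambda(\tfrac12+ip)|=-\tfrac12L(p).$$

The function $\log|\Lambda(a+ip)|$ is harmonic in the strip and grows linearly. It is therefore the Poisson integral of its boundary values, with Fourier multiplier $\cosh(ax)/\cosh(5x/2)$.

Take Fourier transforms in $p$, and use $\cosh\frac{5x}2-\cosh\frac x2=2\sinh\frac{3x}2\sinh x$. The last display then determines $\log|\Lambda|$ up to an affine function of $p$, which evenness makes constant. With $\hat L(x)=\int L(q)\cos(qx)\,dq$, we obtain, for $|a|\le1$,

$$\log|\Lambda(a+ip)|=\log\rho(\delta)+\frac1{4\pi}\int_0^\infty\hat L(x)\,\frac{1-\cosh(ax)\cos(px)}{\sinh\frac{3x}2\,\sinh x}\,dx.\tag{7.8}$$

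As $|p|\to\infty$, the right side is $\hat L(0)|p|/12+O(1)$, while the left side is $\pi\delta|p|/6+O(1)$. Compare these slopes, and insert (7.8) into the definition of $L$. This gives

$$\delta=\frac1{2\pi}\int L,\qquad L(p)=-\log\Big(1-\frac{r(p)^k}{\rho(\delta)}\,e^{-\int K(p,q)L(q)\,dq}\Big).\tag{7.9}$$

Since $K\ge0$ and $\rho(\delta)\ge1$, we have $L\le-\log(1-r^k)$, uniformly over $\delta\in\mathcal I$. By (7.8), $|v_\delta|$ is then uniformly bounded below on $\operatorname{Re}\lambda=\pm\frac12$. By (7.7), the same holds on $\operatorname{Re}\lambda=\pm\frac52$. The minimum principle for the bounded harmonic function

$$\log|\delta\Lambda(\lambda)|-\delta\log|\cos(\pi\lambda/6)|$$

extends this uniform lower bound to the whole strip.

Therefore $\mathcal I$ is also closed, and so $\mathcal I=[0,d_k]$. At $\delta=d_k$ we have $\rho=1$, and (7.9) is exactly (1.1). By uniqueness, $L=L_k$ and $d_k=\delta_k$. Together with (6.3), this proves Theorem 1. ∎

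## References

- [A] O. Angel, Growth and percolation on the uniform infinite planar triangulation, *Geom. Funct. Anal.* 13 (2003).
- [ARS] M. Ang, G. Remy, X. Sun, The moduli of annuli in random conformal geometry, arXiv (2022).
- [AS] O. Angel, O. Schramm, Uniform infinite planar triangulations, *Comm. Math. Phys.* 241 (2003).
- [B] R. Baxter, *Exactly Solved Models in Statistical Mechanics*, Academic Press, 1982.
- [BMS] V. Bazhanov, V. Mangazeev, S. Sergeev, Faddeev–Volkov solution of the Yang–Baxter equation and discrete conformal symmetry, *Nucl. Phys. B* 784 (2007).
- [BN] V. Beffara, P. Nolin, On monochromatic arm exponents for 2D critical percolation, *Ann. Probab.* 39 (2011).
- [BT] A. Bytsko, J. Teschner, Quantization of models with non-compact quantum group symmetry: modular XXZ magnet and lattice sinh-Gordon model, *J. Phys. A* 39 (2006).
- [C] G. Cai, Monochromatic arm exponents for critical planar percolation, arXiv:2611.05101.
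- [CL] N. Curien, J.-F. Le Gall, Scaling limits for the peeling process on random maps, arXiv:1412.5509.
- [CN] F. Camia, C. Newman, Two-dimensional critical percolation: the full scaling limit, *Comm. Math. Phys.* 268 (2006).
- [GM] E. Gwynne, J. Miller, Chordal SLE$_6$ explorations of a quantum disk, arXiv:1701.05172.
- [HS] N. Holden, X. Sun, Convergence of uniform triangulations under the Cardy embedding, *Acta Math.* 230 (2023).
- [LM] J.-F. Le Gall, A. Metz-Donnadieu, Drilling holes in the Brownian disk: the Brownian annulus, arXiv:2407.13544.
- [LSW] G. Lawler, O. Schramm, W. Werner, One-arm exponent for critical 2D percolation, *Electron. J. Probab.* 7 (2002).
- [N] P. Nolin, Near-critical percolation in two dimensions, *Electron. J. Probab.* 13 (2008).
- [NQSZ] P. Nolin, W. Qian, X. Sun, Z. Zhuang, Backbone exponent for two-dimensional percolation, arXiv:2309.05050.
- [PG] V. Pasquier, M. Gaudin, The periodic Toda chain and a matrix generalization of the Bessel function recursion relations, *J. Phys. A* 25 (1992).
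- [R] S. Ruijsenaars, First order analytic difference equations and integrable quantum systems, *J. Math. Phys.* 38 (1997).
- [SW] S. Smirnov, W. Werner, Critical exponents for two-dimensional percolation, *Math. Res. Lett.* 8 (2001).
- [SXZ] X. Sun, S. Xu, Z. Zhuang, Annulus crossing formulae for critical planar percolation, arXiv:2410.04767.
- [V] A. Volkov, Noncommutative hypergeometry, *Comm. Math. Phys.* 258 (2005).
- [Z] Al. Zamolodchikov, On the thermodynamic Bethe ansatz equation in the sinh-Gordon model, *J. Phys. A* 39 (2006).
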